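\documentclass[11pt,leqno]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{invariant}[theorem]{Invariant}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}[theorem]{Algorithm}

\newcommand{\eps}{\epsilon}
\newcommand{\op}[1]{\textnormal{\textsc{#1}}}

\title{A Simple Algorithm for Fully Dynamic Approximate\\ Minimum Cut in Polylogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How quickly a near-minimum cut can be maintained under edge insertions and deletions is a basic question about dynamic graphs. El-Hayek, Henzinger, and Li~\cite{EHL25} obtained a $(1+o(1))$-approximation with $n^{o(1)}$ amortized update time by refining a dynamic expander hierarchy.

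We give a short proof of their theorem that also lowers the update time to $(\log n)^{O(1)}$. It uses no expanders and no recursion. The new ingredient is a data structure that searches a path of a dynamic tree for a small cut by covering the path lazily with edges taken in random order.
\end{abstract}

\section{Introduction}

A minimum cut of a static graph can be computed in near-linear time~\cite{Kar00}. In the fully dynamic version of the problem, edges are inserted and deleted, and an answer is required after every update. Polylogarithmic amortized update times have long been known for connectivity, minimum spanning trees, and $2$-edge connectivity~\cite{HK99,HLT01}, and they are known for minimum cut under insertions alone~\cite{GHT18}. For fully dynamic minimum cut, such a bound was known for estimating the cut size within a factor of $\sqrt{2+o(1)}$~\cite{TK00}, but, to our knowledge, not for a $(1+o(1))$-approximation.

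Two lines of work achieve the latter ratio. The first uses tree packings. Thorup~\cite{Tho07} obtained $\tilde O(\sqrt n)$ worst-case update time by maintaining the smallest cut that crosses a dynamic tree once, and de Vos and Christiansen~\cite{dVC25} reduced the number of trees needed. The second uses dynamic expander decompositions~\cite{GRST21}. Jin, Sun, and Thorup~\cite{JST24} maintained minimum cuts of size $(\log n)^{o(1)}$ exactly in $n^{o(1)}$ time. El-Hayek, Henzinger, and Li~\cite{EHL25} then gave a Monte Carlo $(1+o(1))$-approximation for all cut sizes in $n^{o(1)}$ amortized time. They split expanders along boundary-sparse cuts found by a local search, contract the resulting clusters, and recurse. Their follow-up~\cite{EHL26} makes this hierarchy deterministic and exact for superpolylogarithmic cut sizes, and a recent study~\cite{EHZ26} lists that result as having no known simplification. Exact algorithms for unrestricted cut sizes still take polynomial time per update; see~\cite{KK26}.

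In this paper we return to tree packings and prove the main theorem of~\cite{EHL25} with polylogarithmic update time. We use three results without proof: dynamic minimum spanning forests~\cite{HLT01}, link-cut trees~\cite{ST83}, and Karger's sampling theorem~\cite{Kar99}.

\medskip
\textbf{Technical contribution.} The algorithm has three layers.

\emph{Master algorithm:} Sampling the edges at geometrically decreasing rates reduces the problem to a threshold question for one value $k=O(\eps^{-2}\log n)$: find a cut with fewer than $k$ edges, or report that none exists.

\emph{The bounded mincut algorithm:} We keep deleted edges as \emph{ghosts}, so that the stored graph is $k$-edge-connected, and try to discard them one at a time. If discarding a ghost $uv$ creates a cut with fewer than $k$ edges, then this cut separates $u$ from $v$. By averaging, some tree of a greedy tree packing crosses it exactly once. So it suffices to search the $u$--$v$ path of each tree for an edge that is \emph{covered} fewer than $k$ times. Here a graph edge covers the tree edges on the path between its endpoints.

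\emph{The PathCut algorithm:} Cover counts are hard to maintain, because replacing one tree edge can reroute the paths of very many graph edges. We therefore count only \emph{active} edges. Every edge receives a random rank, and there are two rules.
\begin{enumerate}[label=(\arabic*),noitemsep]
\item When a tree edge is replaced, deactivate all edges that cover it.
\item When a query meets a tree edge covered by fewer than $k$ active edges, activate the inactive edge of lowest rank that covers it.
\end{enumerate}
The work is proportional to the number of activations, so we must show that edges are rarely activated again. Consider a window of $\ell$ operations. The tree edges that survive it form a forest with $O(\ell)$ components. An edge deactivated in the window joins two of these components, and an edge activated in the window is among the $k$ lowest-ranked edges of a cut that crosses the forest at most once, on a queried path. We show that in expectation only $O(k\ell\log n)$ edges have both properties. Summing over dyadic windows gives $O(k\log^2 n)$ activations per operation. The windows occur only in the analysis.

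\emph{Ideas taken from earlier work:} Running several sampling rates in parallel is standard~\cite{Tho07,EHL25}. Ghosts are a variant of the buffering of updates in~\cite{EHL25,EHL26}. The facts on greedy packings in Section~\ref{sec:packing} are essentially from~\cite{PST95,TK00,Tho07}, and the averaging argument appears in~\cite{Kar00,Tho07,dVC25}; we include proofs. Covering tree edges, and restoring covers only as needed, is the approach to $2$-edge connectivity in~\cite{HK99,HLT01}; see~\cite{MPY26} for a recent discussion of the rerouting obstacle. Our analysis uses the sampling argument of Clarkson and Shor~\cite{CS89} and backwards analysis~\cite{Sei93}. Compressing the part of a tree that survives a time window comes from Eppstein's offline algorithm~\cite{Epp94}, and charging pairs of operations to dyadic windows follows P\u{a}tra\c{s}cu and Demaine~\cite{PD06}. What we believe to be new is the reduction to path queries, and PathCut with its analysis.

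\medskip
Together, the three layers give the following result.

\begin{theorem}\label{thm:main}
Let $1/n\le\eps\le1$. There is a randomized algorithm for a fully dynamic unweighted graph with minimum cut size $\lambda$ that maintains a number $\tilde\lambda$ and an implicitly stored cut $S$ such that, after each update, with high probability
\[
\lambda\le\partial S\le\tilde\lambda\le(1+\eps)\lambda ,
\]
where $\partial S$ is the size of $S$. Preprocessing and the first $t$ updates take $(n+t)\cdot(\eps^{-1}\log n)^{O(1)}$ time in total. The value $\tilde\lambda$ is returned in constant time, and the smaller side $S$ of the cut is listed in $O(|S|)$ time.
\end{theorem}

Taking $\eps=1/\log_2 n$ gives a $(1+o(1))$-approximation in polylogarithmic amortized time, and hence the theorem of~\cite{EHL25}. As there, the update sequence must not depend on the random choices of the algorithm. We also obtain an exact Las Vegas algorithm for small cuts (Corollary~\ref{cor:exact}), but not the determinism of~\cite{EHL26}. We have not optimized the exponents.

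\subsection{Organization}
Section~\ref{sec:prelims} fixes notation and states the guarantee of PathCut. Section~\ref{sec:packing} treats tree packings. Section~\ref{sec:dynamic} gives the bounded mincut algorithm, and Section~\ref{sec:master} derives Theorem~\ref{thm:main} from it. Section~\ref{sec:pathcut} presents and analyzes PathCut; it is independent of Sections~\ref{sec:packing}--\ref{sec:master}.

\section{Preliminaries}\label{sec:prelims}

\paragraph{Problem Definition.}
The input is an undirected unweighted graph $G$ on a fixed set $V$ of $n\ge2$ vertices. Parallel edges are allowed, and the number of edges never exceeds a known bound $m=n^{O(1)}$. The graph starts without edges, so an initial graph is given as a sequence of insertions. An update inserts or deletes one edge, and the sequence of updates is fixed in advance. \emph{With high probability} means with probability $1-O(n^{-d})$ for a constant $d$ of our choice.

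\paragraph{Definitions and Notations.}
A \emph{cut} is a set $\varnothing\ne S\subsetneq V$, and an edge \emph{crosses} it if exactly one of its endpoints is in $S$. For a graph or edge set $R$, we write $\delta_R(S)$ for the edges of $R$ that cross $S$, and $\partial_R S=|\delta_R(S)|$ for the \emph{size} of $S$ in $R$. A graph is \emph{$k$-connected} if all its cuts have size at least $k$.

Let $T$ be a tree on $V$ and $h\in T$. We write $S_h$ for the vertex set of a smaller component of $T-h$. An edge \emph{covers} $h$ if it crosses $S_h$, that is, if $h$ lies on the path in $T$ between its endpoints. A \emph{swap} replaces one edge of $T$ so that the result is again a tree on $V$.

We use the following three results.

\begin{theorem}[Theorem 8 of~\cite{HLT01}]\label{thm:msf}
A minimum spanning forest of a weighted $n$-vertex graph that starts without edges can be maintained explicitly and deterministically in $O(\log^4 n)$ amortized time per edge insertion or deletion.
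\end{theorem}

We break ties by a fixed order on the edges, so the forest is unique. Parallel edges are kept in a heap, and only the lightest is passed to the structure.

\begin{theorem}[Link-cut trees~\cite{ST83}]\label{thm:lct}
A forest with edge costs can be maintained in $O(\log n)$ amortized time per operation under the following operations: add or remove an edge, add a number to all costs on the path between two given vertices, and find an edge of minimum cost on such a path.
\end{theorem}

\begin{theorem}[Theorem 2.1 of~\cite{Kar99}]\label{thm:karger}
For every constant $d$ there is a constant $c_d\ge1$ such that the following holds. Let $0<\xi\le1$, and keep each edge of an $n$-vertex multigraph with minimum cut size $\lambda$ independently with probability $p\ge c_d\ln n/(\xi^2\lambda)$. With probability $1-O(n^{-d})$, the size of every cut in the sample is between $1-\xi$ and $1+\xi$ times its expectation.
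\end{theorem}

Throughout, $k$ is an integer with $2\le k\le n^{O(1)}$. The next lemma is the core of the paper, and we prove it in Section~\ref{sec:pathcut}. In it, $T$ need not be a subgraph of $H$: tree edges are objects of their own.

\begin{lemma}[PathCut]\label{lem:pathcut}
Let $T$ be a tree on $V$, and let $H$ be a graph on $V$ that starts without edges and never has more than $M=n^{O(1)}$ edges. There is a randomized data structure, whose answers are always correct, with these operations:
\begin{itemize}[noitemsep]
\item $\op{Insert}(g)$ and $\op{Delete}(g)$ add and remove an edge $g$ of $H$.
\item $\op{Swap}(h,h')$ replaces $T$ by the tree $T-h+h'$.
\item $\op{Query}(u,v)$ returns an edge $h$ on the $u$--$v$ path of $T$ with $\partial_H S_h<k$, or reports that there is none.
\end{itemize}
Any fixed sequence of $N$ operations takes $O(n\log^4n+Nk\log^6 n)$ expected time. Given $h\in T$, the set $S_h$ can be listed in $O(|S_h|)$ time.
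\end{lemma}

\section{Greedy Tree Packing}\label{sec:packing}

Let $H$ be a connected graph with at most $M=n^{O(1)}$ edges, where $M\ge2$, and put $r=\lceil 2k^3\ln M\rceil$.

\begin{definition}
The \emph{greedy packing} of $H$ is the sequence of spanning trees $T_1,\dots,T_r$ defined as follows. The \emph{load} $L_i(f)$ of an edge $f$ is the number of trees among $T_1,\dots,T_i$ that contain it, and $T_i$ is the minimum spanning tree of $H$ for the weights $L_{i-1}$.
\end{definition}

\begin{lemma}\label{lem:once}
Suppose that $H$ can be made $k$-connected by adding one edge. Then every cut $S$ with $\partial_HS<k$ is crossed by exactly one edge of some $T_i$.
\end{lemma}

\begin{proof}
Any partition of $V$ into $q\ge2$ parts has at least $kq/2-1\ge k(q-1)/2$ edges of $H$ between its parts. Let $T$ be a minimum spanning tree for nonnegative weights $w$, and let $\theta\ge0$. If the edges of weight at most $\theta$ form $q$ components, then $T$ has exactly $q-1$ edges heavier than $\theta$, while $H$ has at least $k(q-1)/2$. Integrating over $\theta$ gives $w(T)\le(2/k)\,w(H)$.

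Put $\eta=1/(2k)$ and $w_i(f)=(1+\eta)^{L_i(f)}$. Since $T_{i+1}$ is also a minimum spanning tree for $w_i$,
\[
w_{i+1}(H)=w_i(H)+\eta\,w_i(T_{i+1})\le(1+2\eta/k)\,w_i(H).
\]
Hence $(1+\eta)^{L_r(f)}\le M\exp(2\eta r/k)$ for every edge $f$. Using $\ln M\le2\eta^2r/k$ and $\ln(1+\eta)\ge\eta/(1+\eta)$, we get
\[
L_r(f)\le\frac{2r}{k}(1+\eta)^2<\frac{2r}{k-1}.
\]
The at most $k-1$ edges crossing $S$ therefore have total load less than $2r$. So some tree contains at most one of them, and being a spanning tree, it contains exactly one.
\end{proof}

\begin{lemma}\label{lem:recourse}
While $H$ stays connected, its greedy packing can be maintained deterministically in $O(r^2\log^4n)$ amortized time per update, after $O(r\log^4 n)$ preprocessing time per initial edge. Each update changes the trees by $O(r^2)$ swaps in total.
\end{lemma}

\begin{proof}
We first show that an update changes $L_i$ on at most $i$ other edges. An insertion is the reverse of a deletion, so consider deleting $e$, and let primes refer to $H-e$. We claim that $L_i'(f)\ge L_i(f)$ for all $f\ne e$. By induction on $i$, the only case to check is $L'_{i-1}(f)=L_{i-1}(f)$ and $f\in T_i$. Then $f$ is the lightest edge of some cut of $H$ under $L_{i-1}$. Its weight is unchanged and no other weight has decreased, so it is the lightest edge of the same cut of $H-e$ under $L'_{i-1}$. Thus $f\in T_i'$, which proves the claim. Both $L_i$ and $L_i'$ sum to $i(n-1)$, so the increases add up to $L_i(e)\le i$.

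Keep one instance of Theorem~\ref{thm:msf} per tree. For $i=1,\dots,r$ in turn, give the $i$-th instance the update and the at most $i-1$ changes of $L_{i-1}$. To change a weight, insert a new copy of the edge and then delete the old one. These $O(i)$ operations keep the graph connected, and each causes at most one swap. Finally, $L_i$ can change only on edges where $L_{i-1}$ changed or that took part in a swap, so we find its changes by inspecting $O(i)$ edges.
\end{proof}

\section{The Dynamic Algorithm}\label{sec:dynamic}

This section solves the threshold problem.

\begin{theorem}\label{thm:bounded}
There is a randomized algorithm, whose answers are always correct, that after each update either reports that $G$ is $k$-connected or holds a cut $S$ with $\partial_GS<k$. The smaller side $S$ can be listed in $O(|S|)$ time. Preprocessing and the first $t$ updates take $O((kn+t)\,k^7\log^8n)$ expected time.
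\end{theorem}

\begin{algo}[Bounded Mincut]\label{alg:bounded}
\emph{Data structure:} We store a graph $H\supseteq G$ and call the edges of $H\setminus G$ \emph{ghosts}. At most one further edge, which is not in $H$, is \emph{pending}. We maintain the greedy packing $T_1,\dots,T_r$ of $H$, with $M=n^2(m+k)$, and for each $i$ an instance $\mathcal D_i$ of PathCut on $H$ and $T_i$. Every change of $H$ or $T_i$ is passed to $\mathcal D_i$.

\emph{Preprocessing:} Let $H$ consist of $k$ ghost copies of each edge of a path through $V$. Go to Step~\ref{step:loop}.

\emph{Handling an update:}
\begin{enumerate}[noitemsep]
\item If an edge is pending, return it to $H$ as a ghost.
\item If the update deletes an edge, leave that edge in $H$ as a ghost. If it inserts an edge, let a ghost with the same endpoints become that edge; if there is no such ghost, add the edge to $H$.
\item\label{step:loop} While there is a ghost, remove the oldest ghost $e=uv$ from $H$ and call $\op{Query}(u,v)$ on every $\mathcal D_i$. If some call returns an edge $h$, make $e$ pending, hold the cut $S_h$ of that tree, and stop.
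\item Report that $G$ is $k$-connected.
\end{enumerate}
\end{algo}

\subsection{Correctness}

\begin{invariant}\label{inv}
Before and after each iteration of Step~\ref{step:loop}, the graph $H$ together with the pending edge, if there is one, is $k$-connected.
\end{invariant}

This holds initially, and Steps 1 and 2 preserve it. Consider an iteration that removes $e=uv$. Afterwards $H+e$ is $k$-connected, so $H$ is connected and Lemma~\ref{lem:recourse} applies. If $e$ becomes pending, the invariant holds. Otherwise, suppose for a contradiction that $\partial_HS<k$ for some cut $S$. Then $e$ crosses $S$. By Lemma~\ref{lem:once}, exactly one edge $h$ of some $T_i$ crosses $S$. So $S$ is a side of $T_i-h$, and $h$ lies on the $u$--$v$ path of $T_i$. The query to $\mathcal D_i$ would then have returned an edge. This proves Invariant~\ref{inv}.

If the algorithm holds a cut $S_h$, then $\partial_GS_h\le\partial_HS_h<k$. The tree does not change until the next update, so $S_h$ can be listed by Lemma~\ref{lem:pathcut}. If the algorithm reaches Step 4, then $G=H$ and no edge is pending, so $G$ is $k$-connected.

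\subsection{Running Time Analysis}

Step 2 adds an edge between two vertices only when no ghost joins them. Hence no pair is ever joined by more than $\max\{m,k\}$ edges of $H$, and $H$ has at most $M$ edges.

Up to the $t$-th update, at most $kn+t$ ghosts are created, not counting returns of pending edges. Every iteration of Step~\ref{step:loop}, except possibly the last one of each update, discards a ghost for good. So there are $O(kn+t)$ iterations and changes of $H$. By Lemma~\ref{lem:recourse}, they cost $O((kn+t)r^2\log^4n)$ time in the packing and cause $O((kn+t)r^2)$ PathCut operations.

These operations do not depend on the randomness of PathCut. Indeed, the packing is deterministic, and the algorithm branches only on whether a query returns an edge, which is determined by $H$ and the trees. So Lemma~\ref{lem:pathcut} bounds their expected cost by $O((kn+t)r^2k\log^6n)$. Since $r=O(k^3\log n)$, Theorem~\ref{thm:bounded} follows. \qed

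\begin{corollary}\label{cor:exact}
For $K\le n^{O(1)}$, there is a Las Vegas algorithm that maintains an exact minimum cut whenever $\lambda<K$, and otherwise reports that $\lambda\ge K$. The first $t$ updates take $(n+t)(K\log n)^{O(1)}$ expected time.
\end{corollary}

\begin{proof}
Double every edge, and run Theorem~\ref{thm:bounded} with $k=2j$ for each $j=1,\dots,K$. Instance $j$ holds a cut exactly when $\lambda<j$, and this cut has size less than $j$ in $G$. So the first instance that holds a cut has $j=\lambda+1$, and its cut is minimum.
\end{proof}

\section{Extending to All Values of the Minimum Cut}\label{sec:master}

Let $\xi=\eps/5$, so that $(1+\xi)^2/(1-\xi)\le1+\eps$. Let $k=\lceil2c_d\,\xi^{-2}\ln n\rceil$ for a large constant $d$, and let $p_i=(1+\xi)^{-i}$. Let $I=O(\eps^{-1}\log n)$ be the first index with $(1+\xi)p_Im<1$.

\begin{algo}[Master Algorithm]\label{alg:master}
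For $i=0,\dots,I$, maintain a graph $G_i$ as follows. When an edge is inserted into $G$, make $k$ copies of it and put each into $G_i$ independently with probability $p_i$. When the edge is deleted, delete its copies. Run Algorithm~\ref{alg:bounded} with threshold $k$ on each $G_i$.

After each update, find the smallest $j$ whose instance holds a cut, and let $S$ be that cut. Set $\tilde\lambda=0$ if $j=0$, and $\tilde\lambda=1/((1-\xi)p_j)$ otherwise. If there is no such $j$, answer arbitrarily.
\end{algo}

\begin{lemma}\label{lem:master}
After each update, $\lambda\le\partial_GS\le\tilde\lambda\le(1+\eps)\lambda$ with high probability.
\end{lemma}

\begin{proof}
The graph $G_0$ is $G$ with every edge repeated $k$ times. If $\lambda=0$, then $j=0$ and $\partial_GS=0$. So assume $\lambda\ge1$. Then $G_0$ is $k$-connected.

Let $i^*$ be the first index with $(1+\xi)p_{i^*}\lambda<1$, so $1\le i^*\le I$. For $i\le i^*$ we have $p_i\lambda\ge(1+\xi)^{-2}\ge1/2$. As $G_0$ has minimum cut size $k\lambda$, Theorem~\ref{thm:karger} applies to each of these samples. By a union bound, with high probability
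\[
(1-\xi)\,kp_i\,\partial_GU\le\partial_{G_i}U\le(1+\xi)\,kp_i\,\partial_GU
\qquad\text{for all cuts $U$ and all $i\le i^*$.}
\]
In particular, a minimum cut of $G$ has size less than $k$ in $G_{i^*}$, so $j$ exists and $1\le j\le i^*$. From $\partial_{G_j}S<k$ we get $\partial_GS<\tilde\lambda$. Since $G_{j-1}$ is $k$-connected, we get $1\le(1+\xi)p_{j-1}\lambda=(1+\xi)^2p_j\lambda$. Thus $\tilde\lambda\le(1+\xi)^2\lambda/(1-\xi)\le(1+\eps)\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
An update of $G$ causes at most $k$ updates of each $G_i$, and these are fixed once we condition on the sampling. By Theorem~\ref{thm:bounded}, the expected time of Algorithm~\ref{alg:master} for the first $t$ updates is at most
\[
\tau(t)=O\big((n+t)\,I\,k^8\log^8n\big)=O\big((n+t)\,\eps^{-17}\log^{17}n\big).
\]

To make the time bound hold always, run $\lceil d\log_2n\rceil$ independent copies of the algorithm, each with its own queue of updates. When update $t$ arrives, let each copy work until its queue is empty or it has used $2\tau(t)$ steps since the start. By Markov's inequality, each copy then has an empty queue with probability at least $1/2$, so with high probability some copy does. Answer from such a copy, and arbitrarily if there is none. By Lemma~\ref{lem:master} and a union bound over the copies, the answer is correct with high probability. The total time is $O(\tau(t)\log n)$, and $S$ is listed as in Theorem~\ref{thm:bounded}.
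\end{proof}

\section{The PathCut Algorithm}\label{sec:pathcut}

It remains to prove Lemma~\ref{lem:pathcut}. Every edge of $H$ is either \emph{active} or \emph{inactive}. For $h\in T$, let $a(h)$ be the number of active edges that cover $h$. An edge that is deleted and inserted again counts as a new edge.

\begin{algo}[PathCut]\label{alg:pathcut}\leavevmode
\begin{itemize}[itemsep=2pt]
\item $\op{Insert}(g)$: Add $g$ as an inactive edge, with an independent uniform \emph{rank} in $(0,1)$.\footnote{Ranks of $O(\log n)$ bits suffice. The analysis looks at one set $B$ of at most $M$ edges at a time. With enough bits, two of its ranks tie with probability at most $1/M$, and otherwise their order is uniform. This adds at most $1$ to the expectation in Lemma~\ref{lem:window}.}
\item $\op{Delete}(g)$: Deactivate $g$ if it is active, and remove it.
\item $\op{Swap}(h,h')$: Deactivate all active edges that cover $h$. Then replace $h$ by $h'$.
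\item $\op{Query}(u,v)$: While some edge $h$ on the $u$--$v$ path of $T$ has $a(h)<k$, do the following. If no inactive edge covers $h$, return $h$. Otherwise, activate the inactive edge of lowest rank that covers $h$. If the loop ends without returning, report that there is no such edge.
\end{itemize}
\end{algo}

\subsection{Correctness and Implementation}

If a query returns $h$, then all edges covering $h$ are active, so $\partial_HS_h=a(h)<k$. If it returns nothing, then $\partial_HS_h\ge a(h)\ge k$ along the whole path. It terminates because each iteration that does not return activates an edge.

We store $T$ in a link-cut tree with costs $a(h)$. Activating or deactivating an edge adds $1$ or $-1$ along its path, and a query finds $h$ as a path minimum. When a swap replaces $h$, no active edge covers $h$ any more. Hence no active edge changes its path, all other costs stay correct, and $a(h')=0$.

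To find covering edges we keep two instances of Theorem~\ref{thm:msf}. One contains $T$ and the active edges, and the other contains $T$ and the inactive edges. Tree edges have weight $0$ and edges of $H$ are weighted by rank, so both minimum spanning trees equal $T$. If we delete $h$ from an instance, the replacement edge is its lowest-ranked edge covering $h$, and there is no replacement if no edge covers $h$. We read off the answer and insert $h$ again.

Finally, we keep adjacency lists for $T$. To list $S_h$, traverse the two components of $T-h$ in alternating steps until one is exhausted. This takes $O(|S_h|)$ time.

There are no more deactivations than activations. So $N$ operations with $A$ activations take time
\begin{equation}\label{eq:time}
O\big((n+N+A)\log^4n\big).
\end{equation}

\subsection{Cuts that Cross a Forest at Most Once}

We bound $A$ by a static counting argument. In this subsection, fix a forest $F$ on $V$ with at most $s$ components, and a set $X$ of at most $s$ vertices, called \emph{terminals}.

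\begin{definition}
A cut is \emph{admissible} if no edge of $F$ crosses it, or if exactly one does and that edge lies on a path of $F$ between two terminals. An edge is \emph{external} if its endpoints lie in different components of $F$.
\end{definition}

\begin{lemma}\label{lem:isolated}
Let $R$ be a set of external edges. Call $g\in R$ \emph{isolated in $R$} if $\delta_R(S)=\{g\}$ for some admissible cut $S$. At most $13s$ edges are isolated in $R$.
\end{lemma}

\begin{proof}
Let $R_0\subseteq R$ be maximal such that $F'=F\cup R_0$ is a forest, so $|R_0|<s$. Let $Y$ consist of the terminals and the endpoints of $R_0$, so $|Y|\le3s$. Let $Z$ be the union of all paths of $F'$ between vertices of $Y$. The leaves of $Z$ are in $Y$, so $Z$ has at most $|Y|$ vertices of degree at least $3$. Splitting $Z$ at these vertices and at the vertices of $Y$ divides it into at most $2|Y|\le6s$ paths, which we call \emph{segments}.

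For $g\in R\setminus R_0$, let $P_g$ be the path of $F'$ between its endpoints. Since $g$ is external, $P_g$ contains an edge of $R_0$, and hence a vertex $y_g\in Y$.

Now let $g\in R\setminus R_0$ be isolated by the cut $S$. Some edge of $P_g$ crosses $S$, but no edge of $R_0$ does. As $S$ is admissible, exactly one edge $h_g$ of $F'$ crosses $S$, and it lies in both $P_g$ and $Z$. Moreover,
\begin{equation}\label{eq:private}
h_g\notin P_{g'}\qquad\text{for every $g'\in R\setminus R_0$ other than $g$,}
\end{equation}
since otherwise $P_{g'}$ would cross $S$ exactly once, and $g'$ would cross $S$.

Follow $P_g$ from $y_g$ up to and including $h_g$. This walk stays in $Z$, because $Y$ has a vertex on the far side of $h_g$. It does not start in the interior of a segment, so it enters the segment of $h_g$ through one of its two ends. Assign $g$ to this segment and this end. Suppose two edges $g\ne g'$ receive the same assignment, with $h_g$ no farther from that end than $h_{g'}$. Then $h_g\in P_{g'}$, contradicting~\eqref{eq:private}. So at most $12s$ edges of $R\setminus R_0$ are isolated.
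\end{proof}

\begin{lemma}\label{lem:light}
Let $R$ be a set of external edges. Call $g\in R$ \emph{light in $R$} if it crosses an admissible cut $S$ with $\partial_RS\le k$. At most $39ks$ edges are light in $R$.
\end{lemma}

\begin{proof}
Form $R'$ by keeping each edge of $R$ independently with probability $1/k$. A light edge is isolated in $R'$ if it is kept and the at most $k-1$ other edges of its cut are not. This has probability at least $\frac1k(1-\frac1k)^{k-1}\ge\frac1{3k}$. By Lemma~\ref{lem:isolated}, at most $13s$ edges are isolated in $R'$, and the claim follows by taking expectations.
\end{proof}

\begin{lemma}\label{lem:early}
Let $B$ be a set of at most $M$ external edges in uniformly random order. Call an edge \emph{early} if it is among the first $k$ edges of $\delta_B(S)$ for some admissible cut $S$. The expected number of early edges is at most $39ks(1+\ln M)$.
\end{lemma}

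\begin{proof}
Let $B_j$ be the set of the first $j$ edges. If the $j$-th edge is early, then it is light in $B_j$. Given the set $B_j$, the $j$-th edge is uniform in it. So by Lemma~\ref{lem:light} it is early with probability at most $39ks/j$. Sum over $j$.
\end{proof}

\subsection{Running Time Analysis}

Fix a sequence of $N$ operations, numbered $1,\dots,N$.

\begin{lemma}\label{lem:window}
Let $W$ be a window of at most $\ell$ consecutive operations. The expected number of edges that are both deactivated by a \op{Swap} in $W$ and activated by a \op{Query} in $W$ is $O(k\ell\log n)$.
\end{lemma}

\begin{proof}
Let $F$ consist of the edges that are in $T$ at the start of $W$ and are not removed during $W$. It has at most $\ell+1$ components. Let the terminals be the endpoints of the tree edges removed or added in $W$, and the vertices queried in $W$. We may then take $s=4\ell$. Let $B$ be the set of external edges that belong to $H$ throughout $W$. The forest, the terminals, and $B$ depend only on the operations, so the ranks order $B$ uniformly at random.

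At most $\ell$ edges are inserted or deleted in $W$. By Lemma~\ref{lem:early}, it suffices to show that every other edge $g$ counted in the statement belongs to $B$ and is early.

When $\op{Swap}(h,h')$ deactivates $g$, the endpoints of $g$ lie in different components of $T-h$, which contains $F$. So $g$ is external, and $g\in B$.

Now consider the moment when $\op{Query}(u,v)$ activates $g$ to cover a tree edge $h$. We claim that $S_h$ is admissible. Since $F\subseteq T$, no edge of $F$ other than $h$ crosses it. If $h\in F$, take the maximal subpath of the $u$--$v$ path that contains $h$ and lies in $F$. Each of its ends is $u$, $v$, or an endpoint of an edge of $T\setminus F$, and is therefore a terminal. This proves the claim. By the choice of $g$, every edge of lower rank that covers $h$ is active, and there are at most $a(h)<k$ of these. So $g$ is among the first $k$ edges of $\delta_B(S_h)$, and it is early.
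\end{proof}

\begin{lemma}\label{lem:activations}
The expected number of activations is $O(Nk\log^2n)$.
\end{lemma}

\begin{proof}
At most $N$ activations are the first activation of their edge. Any other activation, say of $g$ at time $t_2$, follows a most recent deactivation of $g$ by a \op{Swap} at a time $t_1<t_2$. Charge it to the smallest dyadic window $\{j\ell+1,\dots,(j+1)\ell\}$, with $\ell$ a power of two, that contains $t_1$ and $t_2$.

Then $t_1$ is in the first half of the window and $t_2$ is in the second. So $g$ is present and inactive at the midpoint, and the charged activation is its first one after the midpoint. Hence an edge is charged to a window at most once. A window of length $\ell$ thus receives at most $M$ charges, and $O(k\ell\log n)$ in expectation by Lemma~\ref{lem:window}.

At most $2N/\ell$ windows of length $\ell$ have their midpoint before operation $N$. Each of the $O(\log n)$ lengths $\ell\le M$ therefore contributes $O(Nk\log n)$ expected charges. The lengths $\ell>M$ contribute at most $\sum_{\ell>M}2NM/\ell\le4N$ together, where the sum is over powers of two.
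\end{proof}

Substituting Lemma~\ref{lem:activations} into~\eqref{eq:time} gives expected time $O(n\log^4n+Nk\log^6n)$. This proves Lemma~\ref{lem:pathcut} and completes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
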